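\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{uniqlemma}{Uniqueness Lemma}
\newtheorem*{masslemma}{Mass Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\theo}{\mathcal{O}}
\newcommand{\pline}{{\mathbf P}^1}
\newcommand{\boldc}{{\mathbf C}}
\newcommand{\boldq}{{\mathbf Q}}
\newcommand{\boldr}{{\mathbf R}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Coh}{\operatorname{Coh}}
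\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\numberwithin{equation}{section}

\begin{document}

\title[Stability conditions on ruled surfaces and products]{Spaces of Stability Conditions on Ruled Surfaces and Products over Curves of Positive Genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix a smooth complex projective curve $C$ of positive genus and a smooth projective variety $Y$; we determine all Bridgeland stability conditions on $C\times Y$, with respect to the product lattice, in terms of those on $Y$. They form the open cone in the tangent bundle of $\Stab(Y)$ consisting of the directions in which the phases of all semistable objects decrease at a rate bounded away from zero. In particular, $\Stab(C\times Y)$ does not depend on $C$ and has the homotopy type of $\Stab(Y)$. The same method describes, by explicit inequalities, the entire stability manifold of every geometrically ruled surface over $C$.
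\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

In this work, we classify the Bridgeland stability conditions on two kinds of fiber bundles over a curve $C$ of positive genus: geometrically ruled surfaces, and products $C\times Y$ with an arbitrary smooth projective variety $Y$.

Nevins \cite{Nev} studied moduli of framed sheaves on the ruled surfaces ${\mathbf P}(L\oplus\theo)$, chiefly for $L$ of degree zero on an elliptic curve. The usual stability conditions were ill suited to his localization argument, so he worked with the whole moduli stack. This raises the question of which notions of stability these surfaces carry at all. Bridgeland's theory \cite{Bri} gives the question a precise form: the stability conditions on the derived category of a variety $X$ form a complex manifold $\Stab(X)$, and one asks for this manifold together with its central charges. The answer is known for curves (\cite{Bri}, \cite{Mac}, \cite{Oka}). In higher dimensions one more often knows an open subset, a component, or a homotopy type.

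For products we obtain a complete answer. A stability condition on $C\times Y$ restricts to a stability condition $\tau$ on the fibers, with central charge $Z_\tau$. The rest of its central charge is a second linear function $W$ on the lattice of $Y$, that is, a tangent vector to $\Stab(Y)$ at $\tau$. Theorem \ref{productthm} states that
\[
\Stab(C\times Y)\;\cong\;\Bigl\{(\tau,W)\in T\Stab(Y)\ \Big|\ \sup_{F\ \tau\text{-semistable}}\im\frac{W(F)}{Z_\tau(F)}<0\Bigr\}.
\]
This holds for every $Y$, on every connected component, and in every positive genus. For a ruled surface ${\mathbf P}(\cV)$, Theorem \ref{ruledthm} gives a similar and entirely explicit description, in which the surface enters only through the number $\mu_{\max}(\cV)-\mu(\cV)$. In particular, all of Nevins's surfaces with $\deg L=0$ have the same stability manifold as $C\times\pline$.

Parts of this picture were known. Liu \cite{Liu} used the constant families of t-structures of Abramovich and Polishchuk (\cite{AP}, \cite{Pol}) to construct stability conditions on $C\times Y$, among them ones with $W$ proportional to $Z_\tau$; his support property is for a quotient of the product lattice. Fu--Li--Zhao \cite{FLZ} showed how to exploit invariance under $\Pic^0$. Building on this, Li--Macr\`i--Perry--Stellari--Zhao \cite{LMPSZ} proved that a stability condition restricts to the objects supported on a fiber, and that these restrictions and the central charge determine it. They ask, for products of curves, which central charges occur. The preprint \cite[\S5]{HR} defines the restriction to a fiber of a product and lifts continuous families of stability conditions from the fiber. On surfaces, the geometric stability conditions are described in terms of a Le Potier function in \cite{FLZ} and \cite{Del}. On ruled surfaces, Uchiba \cite{Uch} studied further stability conditions obtained by the gluing method of \cite{CP}, and \cite[Theorem D]{CS} proves that the stability manifold is contractible when the base has positive genus. To our knowledge, the exact descriptions given here are new.

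The necessity of our inequalities is easy; the work lies in their sufficiency. We prove an a priori estimate, the Mass Lemma, which bounds the mass of the general fiber of a semistable object by the central charge of the object. It remains valid up to the boundary of the cone, so a stability condition can be deformed all the way to that boundary. Like Liu's quadratic inequality, it is proved by spreading out the Harder--Narasimhan filtration of the general fiber. We do not treat a rational base or singular fibers, and we do not compute the algebra of Hecke operators that motivated \cite{Nev}.

In Section \ref{restriction} we restrict stability conditions to fibers and obtain the necessary inequalities. In Section \ref{masssection} we prove the Mass Lemma and a companion estimate for direct images. Section \ref{products} contains the classification for products, and Section \ref{ruled} the classification for ruled surfaces.

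\section{The Stability Manifold: Definition and Restriction to Fibers}\label{restriction}

In this section, we embed $\Stab(X)$ as an open subset of the tangent bundle of the stability manifold of the fiber.

\subsection{Notation and Definition of the Stability Manifold}

We work over $\boldc$. All functors are derived, and $D(X)$ is the bounded derived category of coherent sheaves. Fix a smooth connected projective curve $C$ of genus $g\geq1$ and a fiber bundle $q:X\to C$, with fiber $Y$, of one of the two types below. For $c\in C$, let $\iota_c:Y\to X$ be the inclusion of the fiber, and put $E_c=\iota_c^*E$. We omit $q^*$ when twisting by a line bundle or divisor of $C$.

\smallskip
\emph{Type P.} Here $X=C\times Y$, where $Y$ is a smooth connected projective variety, and $p:X\to Y$ is the projection. Fix a homomorphism $v:K_0(Y)\to\Lambda$ to a lattice of finite rank that factors through the numerical Grothendieck group. Set $r(E)=v(E_c)$ and $d(E)=v(p_*E)$.

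\smallskip
\emph{Type R.} Here $X={\mathbf P}(\cV)$, where $\cV=q_*\theo_X(1)$ has rank two, and $Y=\pline$. Let $f$ be the class of a fiber and $\xi=c_1(\theo_X(1))-\mu(\cV)f$, so that $\xi^2=0$ and $\xi f=1$. Take $\Lambda=K_0(\pline)$, and identify $\Lambda_\boldq$ with $\boldq[\xi]/(\xi^2)$ by the Chern character. Define $r(E),d(E)\in\Lambda_\boldq$ by $\operatorname{ch}(E)=r(E)+f\,d(E)$.

\smallskip
In both types $v_X=(r,d)$ is numerical, $r(E)=v(E_c)$ for every $c$, and $v_X(\iota_{c*}F)=(0,v(F))$. Every central charge that factors through $v_X$ has the form
\begin{equation}\label{charge}
Z=Z_Y\circ d+W\circ r,\qquad Z_Y,W\in\Hom(\Lambda,\boldc).
\end{equation}

\begin{defn}
A \emph{pre-stability condition} on $X$ is a locally finite stability condition $\sigma=(Z,\cP)$ in the sense of \cite{Bri}, with $Z$ as in \eqref{charge}. It is a \emph{stability condition} if it has a \emph{support constant}, that is, a number $K$ with $\|v_X(E)\|\leq K|Z(E)|$ for every semistable $E$. The stability conditions form the manifold $\Stab(X)$. We define $\Stab(Y)$ in the same way, using $v$.
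\end{defn}

\begin{remark}
In type R, the map $v_X$ is injective on the numerical Grothendieck group, so $\Stab(X)$ is the full numerical stability manifold. By the K\"unneth formula, the same holds in type P if $\Lambda=K_{\rm num}(Y)$ and $H^{\rm odd}(Y,\boldq)=0$.
\end{remark}

We write $\cP(a,b]$, $\cP(>a)$, and so on for the subcategories of objects whose Harder--Narasimhan (HN) factors have phases in the indicated range. Stability conditions on $Y$ are written $\tau=(Z_\tau,\cQ)$. We will use three general facts.

\begin{enumerate}
\item[(D)] (\cite{Bri}, \cite[Proposition A.5]{BMS}, \cite[Theorem 1.2]{Bay}) The map $\sigma\mapsto Z$ is a local isomorphism. Suppose that a real quadratic form $Q$ is nonnegative on the classes of $\sigma$-semistable objects. Then any path of central charges that starts at $Z$, and along which $Q$ is negative definite on the kernel, lifts to a path starting at $\sigma$. In particular, taking $Q=K^2|Z|^2-\|\cdot\|^2$, one can lift any segment of length less than $1/K$.
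\item[(I)] (\cite[\S3.5]{Pol}) A connected algebraic group of autoequivalences fixes every numerical locally finite stability condition. This applies to tensoring by $\Pic^0(C)$.
\item[(M)] (\cite[Proposition 3.3]{Ike}) If $E$ has HN factors $E_j$ of phases $\phi_j$, put $m_t(E)=\sum|Z(E_j)|e^{t\phi_j}$ for $t\in\boldr$. Then $m_t(E)\leq m_t(E')+m_t(E'')$ for every exact triangle $E'\to E\to E''$.
\end{enumerate}
The \emph{mass} of an object is $m=m_0$.

\subsection{Restriction to the Fibers}

\begin{defn}
A pre-stability condition $\sigma$ on $X$ \emph{has fiber} $\tau\in\Stab(Y)$ if $Z_Y=Z_\tau$ and $\iota_{c*}\cQ(\psi)\subset\cP(\psi)$ for all $c\in C$ and $\psi\in\boldr$.
\end{defn}

In type R, fact (I) shows that this does not depend on how the fibers are identified with $\pline$. The first step in the next proof is the argument of \cite{FLZ} and \cite{LMPSZ}; see also \cite[Lemma 5.2]{HR}.

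\begin{prop}\label{restrict}
Let $\sigma$ be a pre-stability condition on $X$. For each $c$, the categories
\[
\cQ_c(\psi)=\{F\in D(Y)\mid\iota_{c*}F\in\cP(\psi)\}
\]
form a slicing. If $\sigma$ is a stability condition, this slicing is independent of $c$. Thus $\sigma$ has a fiber $\tau$, and $\tau$ depends continuously on $\sigma$.
\end{prop}

\begin{proof}
Let $T$ be supported on the fiber over $c$. Then $T\otimes N\cong T$ for $N\in\Pic^0(C)$, so by (I) this group permutes the finitely many stable factors of $T$. The group is divisible, and hence fixes each factor $A$.

Suppose that the support of a cohomology sheaf $H$ of $A$ dominates $C$. The direct image on $C$ of a sufficiently ample twist of $H$ is then a sheaf of some rank $\rho>0$ that is fixed by $\Pic^0(C)$. Taking determinants gives $N^{\rho}\cong\theo_C$ for all $N\in\Pic^0(C)$, which is false since $g\geq1$. So $A$ is supported on finitely many fibers. Objects on different fibers are orthogonal, so the filtration of $T$ splits according to fibers. It follows that all stable factors of $T$ lie over $c$.

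Trivialize $X$ near $c$. Direct image along the resulting projection to $Y$ is a functor $p_*$ on objects supported over $c$, and $p_*\iota_{c*}=\operatorname{id}$. Let $A$ be stable and supported over $c$. A local parameter at $c$ acts nilpotently on $A$, hence by zero, so $\iota_{c*}A_c\cong A\oplus A[1]$. Applying $\iota_{c*}p_*$ gives
\[
\iota_{c*}p_*A\oplus\iota_{c*}p_*A[1]\cong A\oplus A[1].
\]
By the Krull--Schmidt theorem, $\iota_{c*}p_*A\cong A$. Thus $p_*$ takes the objects of $\cP(\psi)$ supported over $c$ into $\cQ_c(\psi)$. Applying $p_*$ to the HN filtration of $\iota_{c*}F$ now gives an HN filtration of $F$. The required vanishing of morphisms holds because $\iota_{c*}$ is faithful. So $\cQ_c$ is a slicing, and $\iota_{c*}$ preserves HN filtrations.

Now let $\sigma$ be a stability condition. The pair $(Z_Y,\cQ_c)$ inherits a support constant; write $m_t^c$ for its mass function. Given $c,c'\in C$ and $F\in D(Y)$, trivialize $X$ over an open set $U$ containing both points, and extend $\theo_U\boxtimes F$ to an object $G\in D(X)$. There is a triangle
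\[
G\longrightarrow G(nc)\longrightarrow\theo_{nc}\boxtimes F .
\]
If $F_j$ are the HN factors of $F$ for $\cQ_c$, then the HN factors of the third term are $\theo_{nc}\boxtimes F_j$. By (M),
\[
m_t^c(F)=\lim_{n\to\infty}m_t(G(nc))/n .
\]
The objects $G(nc)$ and $G(nc')$ differ by an element of $\Pic^0(C)$, so $m_t^c(F)=m_t^{c'}(F)$ for all $t$. This function of $t$ determines the phases of the HN factors of $F$, and therefore $\cQ_c=\cQ_{c'}$. Finally, restriction does not increase the distance between slicings, which gives continuity.
\end{proof}

By continuity and (D), the fiber is constant along any path in $\Stab(X)$ on which $Z_Y$ is constant.

\subsection{Comparison of Phases}

\begin{lemma}\label{phases}
Suppose that the pre-stability condition $\sigma$ has fiber $\tau$.
\begin{enumerate}
\item If $E\in\cP(\phi)$, then $E_c\in\cQ[\phi,\phi+1]$ for all $c$.
\item If $E_c\in\cQ(\leq a)$ for all $c$, then $E\in\cP(\leq a)$.
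\item If $E_c\in\cQ(>a)$ for all $c$, then $E\in\cP(>a-1)$. The same holds with $\geq$ in place of $>$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from the adjunctions
\[
\Hom(E_c,F)=\Hom(E,\iota_{c*}F),\qquad\Hom(F,E_c)=\Hom(\iota_{c*}F[-1],E).
\]

For (2), take a triangle $A\to E\to B$ in which $A$ is the first HN factor, of phase $\phi$. By (1), $B_c[-1]\in\cQ(<\phi)$. If $\phi>a$, then $A_c\in\cQ(<\phi)$, whereas $A_c\in\cQ(\geq\phi)$ by (1). So $A_c=0$ for all $c$, which is impossible since $A\neq0$.

For (3), let $B$ be the last HN factor instead, of phase $\phi$. Then $A_c[1]\in\cQ(>\phi+1)$. If all $E_c$ lay in $\cQ(>\phi+1)$, then so would all $B_c$, and (1) would give $B=0$.
\end{proof}

The following lemma is due to \cite{LMPSZ}; we include the short proof.

\begin{uniqlemma}
Two stability conditions on $X$ with the same central charge and the same fiber are equal.
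\end{uniqlemma}

\begin{proof}
Call the slicings $\cP$ and $\cP'$. Lemma \ref{phases} gives $\cP'(\psi)\subset\cP[\psi-1,\psi+1]$. Let $E\in\cP(\phi)$, and take a triangle $A\to E\to B$ in which $A$ is the first HN factor for $\cP'$, of phase $\psi$. If $\psi>\phi$, then $E$ and $B[-1]$ lie in $\cP(<\psi)$, so $A\in\cP[\psi-1,\psi)$. This contradicts $Z(A)\in\boldr_{>0}e^{i\pi\psi}$. In the same way, a last HN factor of phase $\psi<\phi$ would lie in $\cP(\psi,\psi+1]$, which is also impossible. So $E\in\cP'(\phi)$.
\end{proof}

\begin{cor}\label{embedding}
The map $\sigma\mapsto(\tau,W)$ is an open embedding of complex manifolds
\[
\Stab(X)\longrightarrow\Stab(Y)\times\Hom(\Lambda,\boldc)=T\Stab(Y).
\]
For each $\sigma$ there is an $\epsilon>0$ with the following property: if $E_c\in\cQ(\psi)$ for every $c$, then
\begin{equation}\label{necessary}
\im\bigl(e^{-i\pi\psi}Z(E)\bigr)\leq-\epsilon\,|Z_\tau(E_c)|.
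\end{equation}
\end{cor}

\begin{proof}
The map is continuous and injective, and it respects the charts given by central charges. For small $\epsilon>0$, the pair $(\tau,W+i\epsilon Z_\tau)$ therefore also comes from a stability condition. By Lemma \ref{phases}, the HN factors of $E$ for that stability condition have phases in $[\psi-1,\psi]$. This gives \eqref{necessary}.
\end{proof}

It remains to find the image of this embedding.

\section{The Mass Lemma and its Relatives}\label{masssection}

Throughout this section, $\sigma$ is a pre-stability condition with fiber $\tau$. We do not assume that $\sigma$ has a support constant; our aim is to produce one.

\subsection{Relative Hearts}

\begin{defn}
A \emph{relative heart at $\psi$} is a noetherian heart $\cA_\psi$ of a bounded t-structure on $D(X)$ that is preserved by tensoring with line bundles on $C$ and contains $\iota_{c*}\cQ(\psi-1,\psi]$ for every $c$. We write $\cD^{>\psi}$ and $\cD^{\leq\psi}$ for the objects whose cohomology with respect to $\cA_\psi$ lies in negative and nonnegative degrees, respectively. The truncation triangle of $E$ is written $E^{>\psi}\to E\to E^{\leq\psi}$.
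\end{defn}

\begin{lemma}\label{hearts}
Let $\cA_\psi$ be a relative heart.
\begin{enumerate}
\item If $E\in\cD^{\leq\psi}$, then $E_c\in\cQ(\leq\psi)$ for all but finitely many $c$.
\item $E\in\cD^{>\psi}$ if and only if $E_c\in\cQ(>\psi)$ for all $c$.
\item $\cP(>\psi)\subset\cD^{>\psi}\subset\cP(>\psi-1)$, and $\cD^{\leq\psi}\subset\cP(\leq\psi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The functor $\iota_{c*}$ is t-exact and kills no nonzero object, so it detects cohomological degrees. The object $\iota_{c*}E_c$ is the cone of the natural map $s_c:E\to E(c)$.

For (1) we may assume that $E\in\cA_\psi$. The kernel $K_c\subset E$ of $s_c$ is supported over $c$. The map $s_c$ vanishes on $K_c$ and is invertible on $K_{c'}$ for $c'\neq c$, so the sum of the $K_c$ is direct. Since $\cA_\psi$ is noetherian, almost all $K_c$ vanish. This proves (1).

In (2), the forward implication follows from the description of $\iota_{c*}E_c$ as a cone. Conversely, suppose that all $E_c$ lie in $\cQ(>\psi)$, and that the top nonzero cohomology object $H$ of $E$ lies in nonnegative degree. Then $s_c:H\to H(c)$ is surjective for every $c$. By the proof of (1) it is invertible for almost all $c$, so $H$ is supported on finitely many fibers. For a suitable effective divisor $D$ on $C$, the map $H\to H(D)$ is then both zero and surjective. Hence $H=0$, a contradiction.

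The first two inclusions in (3) follow from (2) and Lemma \ref{phases}. The last follows from the first by taking right orthogonals.
\end{proof}

By (2), the categories $\cD^{>\psi}$ decrease as $\psi$ increases. We may always take $\cA_{\psi+1}=\cA_\psi[1]$.

\subsection{The Mass of the General Fiber}

Let $\Phi\subset\boldr$ be the set of phases of nonzero $\tau$-semistable objects. It is countable and invariant under integer translation.

\begin{masslemma}
Suppose that a relative heart $\cA_\psi$ exists for each $\psi\in\Phi$. Suppose also that there is a $\delta>0$ such that
\begin{equation}\label{margin}
\im\bigl(e^{-i\pi\psi}Z(A)\bigr)\leq-\delta\,|Z_\tau(A_c)|
\end{equation}
whenever $\psi\in\Phi$, $A\in\cA_\psi$, and $c$ is a point with $A_c\in\cQ(\psi)$; here $A_c=0$ is allowed. Then every $\sigma$-semistable object $E$ satisfies
\begin{equation}\label{massbound}
\delta\,m(E_c)\leq|Z(E)|
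\end{equation}
for all $c$ outside a countable set.
\end{masslemma}

\begin{proof}
Let $E\in\cP(\phi)$. For $\psi\in\Phi\cap[\phi,\phi+1]$, Lemma \ref{hearts}(3) gives $E^{>\psi}\in\cP(>\psi-1)$ and $E^{\leq\psi}\in\cP(\leq\psi)$. Rotating the truncation triangle improves this to
\begin{equation}\label{twocones}
E^{>\psi}\in\cP(\psi-1,\phi],\qquad E^{\leq\psi}\in\cP[\phi,\psi].
\end{equation}
By Lemma \ref{hearts}(1) and (2), for $c$ outside a countable set all of these triangles restrict to the HN truncations of $E_c$. Fix such a $c$.

Choose $\psi_1<\dots<\psi_n$ in $\Phi\cap[\phi,\phi+1]$ so that $\psi_1<\phi+1$ and the list includes the phases of all HN factors of $E_c$. This is possible by Lemma \ref{phases}(1). Put $E_0=0$ and $E_j=E^{\leq\psi_j}$, and form the triangles
\[
A_j\longrightarrow E_j\longrightarrow E_{j-1}.
\]
Each $A_j$ lies in $\cD^{\leq\psi_j}$. It also lies in $\cD^{>\psi_j-1}$: for $j\geq2$ because $A_j=(E_j)^{>\psi_{j-1}}$, and for $j=1$ by \eqref{twocones} and Lemma \ref{hearts}(3). So $A_j\in\cA_{\psi_j}$. Its fiber at $c$ is the HN factor of $E_c$ of phase $\psi_j$, possibly zero; let $M_j$ be the mass of that factor.

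Put $R=|Z(E)|$, $\theta_j=\pi(\psi_j-\phi)\in[0,\pi]$, and $z_j=e^{-i\pi\phi}Z(E_j)$. We claim that
\[
z_j=a_jR+b_je^{i\theta_j}\qquad\text{with}\quad0\leq a_j\leq1,\quad b_j\geq0 .
\]
Suppose first that $0<\theta_j<\pi$. By \eqref{twocones}, $z_j$ lies in the cone spanned by $1$ and $e^{i\theta_j}$, while $R-z_j$ lies in the cone spanned by $1$ and $-e^{i\theta_j}$. This is the claim. If $\theta_j=0$, then \eqref{twocones} gives $z_j\in[0,R]$, and we take $b_j=0$. If $\theta_j=\pi$, it gives $z_j=R$, and we take $a_j=1$ and $b_j=0$.

Set $a_0=0$. The term of $z_{j-1}$ involving $b_{j-1}$ contributes a nonpositive amount to $\im(e^{-i\theta_j}z_{j-1})$. So \eqref{margin}, applied to $A_j$, yields
\[
\delta M_j\leq\im\bigl(e^{-i\theta_j}(z_{j-1}-z_j)\bigr)\leq(a_j-a_{j-1})R\sin\theta_j .
\]
It follows that $a_j\geq a_{j-1}$ when $0<\theta_j<\pi$. The same is true when $\theta_j=0$, since then $j=1$, and when $\theta_j=\pi$, since then $a_j=1$. Hence $\delta M_j\leq(a_j-a_{j-1})R$ for all $j$. Summing over $j$ proves the lemma.
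\end{proof}

\subsection{Direct Images}

The Mass Lemma controls $r(E)$. In type P we control $d(E)$ by estimating the phases of $p_*E$. For the rest of this section, let $X=C\times Y$. For nonzero $\tau$-semistable $F$, put $w(F)=W(F)/Z_\tau(F)$, and assume that there is a constant $b$ with
\begin{equation}\label{wbound}
\im w(F)<0\quad\text{and}\quad|w(F)|\leq b\qquad\text{for all such $F$.}
\end{equation}
Fix an integer $l\geq2b$. Then
\begin{equation}\label{args}
\arg(w(F)+l)\in(-\pi/4,0),\qquad\arg(w(F)-l)\in(-\pi,-3\pi/4).
\end{equation}

For a line bundle $N$ on $C$ there are adjunctions
\begin{equation}\label{adj}\begin{split}
\Hom(F,p_*(E\otimes N))&=\Hom(N^{-1}\boxtimes F,E),\\
\Hom(p_*(E\otimes N),F)&=\Hom\bigl(E,(K_C\otimes N^{-1})\boxtimes F[1]\bigr).
\end{split}\end{equation}
If $F\in\cQ(\psi)$, then $N\boxtimes F\in\cP[\psi-1,\psi]$ by Lemma \ref{phases}. Consequently,
\begin{equation}\label{crude}
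E\in\cP(\phi)\quad\text{implies}\quad p_*(E\otimes N)\in\cQ[\phi-1,\phi+1].
\end{equation}

\begin{lemma}\label{constant}
Let $F\in\cQ(\psi)$, and let $M$ be a line bundle on $C$.
\begin{enumerate}
\item If $\deg M\geq l+2g-1$, then $M\boxtimes F\in\cP(>\psi-\frac14)$.
\item If $\deg M\leq-l-1$, then $M\boxtimes F\in\cP(\leq\psi-\frac34)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\theta=\psi-\frac14$ in case (1) and $\theta=\psi-\frac34$ in case (2), and write $I(z)=\im(e^{-i\pi\theta}z)$. Let $G=M\boxtimes F$, and take the triangle $A\to G\to B$ with $A\in\cP(\theta,\psi]$ and $B\in\cP[\psi-1,\theta]$. By Lemma \ref{phases}, $A_c\in\cQ(>\theta)$ and $B_c\in\cQ(\leq\theta+1)$. The triangle $A_c\to F\to B_c$ then gives
\[
A_c\in\cQ(\theta,\psi],\qquad B_c\in\cQ[\psi,\theta+1]\qquad\text{for all $c$.}
\]

(1) Let $N$ have degree $-l$. Then $H^1(M\otimes N)=0$, so $p_*(G\otimes N)\in\cQ(\psi)$. Applying \eqref{crude} to $A$ and $B$, we find that $p_*(B\otimes N)\in\cQ(\theta,\theta+1]$. Its class is $d(B)-l\,r(B)$, so $I(Z_\tau(d(B)-l\,r(B)))\geq0$. On the other hand, $I(Z(B))\leq0$. Subtracting gives
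\[
I\bigl((W+lZ_\tau)(B_c)\bigr)\leq0 .
\]
By \eqref{args}, every HN factor of $B_c$ contributes a strictly positive amount to the left side. So $B_c=0$ for all $c$, and $B=0$.

(2) Let $N$ have degree $l$. Then $H^0(M\otimes N)=0$, so $p_*(G\otimes N)\in\cQ(\psi-1)$. Now \eqref{crude} gives $p_*(A\otimes N)\in\cQ(\theta-1,\theta]$, whence $I(Z_\tau(d(A)+l\,r(A)))\leq0$. Since $I(Z(A))\geq0$, we get
\[
I\bigl((W-lZ_\tau)(A_c)\bigr)\geq0 .
\]
By \eqref{args}, every HN factor of $A_c$ contributes a strictly negative amount. So $A=0$.
\end{proof}

\begin{prop}\label{support}
Suppose that \eqref{wbound} and the hypotheses of the Mass Lemma hold. Then $\sigma$ has a support constant that depends only on $g$, $b$, $\delta$, and a support constant $K_\tau$ of $\tau$.
\end{prop}

\begin{proof}
Let $E\in\cP(\phi)$, and put $R=|Z(E)|$ and $k=l+2g-1$. By \eqref{massbound}, $\|r(E)\|\leq K_\tau R/\delta$. Choose distinct points $c_1,\dots,c_{2k}$ at which \eqref{massbound} holds. Let $N_-$ be a line bundle of degree $-k$, and put
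\[
N_+=N_-(c_1+\dots+c_{2k}),\qquad P_\pm=p_*(E\otimes N_\pm).
\]
There is a triangle
\[
P_-\longrightarrow P_+\longrightarrow T=\bigoplus_jE_{c_j},\qquad\text{with}\quad m(T)\leq2kR/\delta .
\]
By Lemma \ref{constant}, \eqref{adj} and \eqref{crude},
\[
P_-\in\cQ(\leq\phi+\tfrac14),\qquad P_+\in\cQ[\phi-\tfrac14,\phi+1].
\]

Let the HN factors of $P_+$ have masses $M_j$ and phases $\phi+\alpha_j/\pi$, so that $-\pi/4\leq\alpha_j\leq\pi$. Take cohomology with respect to the heart $\cQ(\phi+\frac14,\phi+\frac54]$. Since $H^0(P_-)=0$, the object $H^0(P_+)$ is a subobject of $H^0(T)$. Therefore
\[
\sum_jM_j\max\{0,\sin(\alpha_j-\pi/4)\}\leq m(T).
\]
We also have $\sum M_j\cos\alpha_j\leq|Z_\tau(P_+)|$. For $-\pi/4\leq\alpha\leq\pi$,
\[
\cos\alpha+2\sqrt2\,\max\{0,\sin(\alpha-\pi/4)\}\geq1/\sqrt2 ;
\]
indeed, on $[\pi/4,\pi]$ the left side is $2\sin\alpha-\cos\alpha$. It follows that
\[
m(P_+)\leq\sqrt2\,|Z_\tau(P_+)|+4\,m(T).
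\]
The class of $P_+$ is $d(E)+k\,r(E)$, so
\[
|Z_\tau(P_+)|=\bigl|Z(E)+(kZ_\tau-W)(r(E))\bigr|\leq R+(k+b)R/\delta .
\]
Thus $\|d(E)+k\,r(E)\|\leq K_\tau\,m(P_+)$ is at most a constant of the required kind times $R$. Together with the bound on $r(E)$, this completes the proof.
\end{proof}

\section{Stability Conditions on Products}\label{products}

In this section $X=C\times Y$ is of type P.

\subsection{The Classification}

\begin{thm}\label{productthm}
Let $C$ be a smooth projective curve of positive genus and $Y$ any smooth projective variety. The map $\sigma\mapsto(\tau,W)$ is an isomorphism of complex manifolds from $\Stab(C\times Y)$ onto
\[
\mathcal U(Y)=\Bigl\{(\tau,W)\in T\Stab(Y)\ \Big|\ \sup_F\,\im\frac{W(F)}{Z_\tau(F)}<0\Bigr\},
\]
where $F$ runs over the nonzero $\tau$-semistable objects.
\end{thm}

The quantity $\frac1\pi\im(W(F)/Z_\tau(F))$ is the derivative of the phase of $Z_\tau(F)$ in the direction $W$. Each fiber of $\mathcal U(Y)\to\Stab(Y)$ is a convex cone that contains $\zeta Z_\tau$ whenever $\im\zeta<0$. This has the following consequences.

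\begin{cor}\mbox{}
\begin{enumerate}
\item The manifold $\Stab(C\times Y)$, with its central charge map, is the same for all curves $C$ of positive genus.
\item For every $\tau\in\Stab(Y)$ and every $\zeta$ with $\im\zeta<0$, the product charge $Z_\tau\circ(d+\zeta r)$ belongs to a unique stability condition with fiber $\tau$. In particular, the support property holds on all of $\Lambda\oplus\Lambda$.
\item The section $\tau\mapsto(\tau,-iZ_\tau)$ embeds $\Stab(Y)$ as a deformation retract of $\Stab(C\times Y)$.
\end{enumerate}
\end{cor}

\subsection{Preliminaries}

Call $\tau$ \emph{rational} if $Z_\tau(\Lambda)\subset\boldq[i]$. Rational stability conditions are dense in $\Stab(Y)$. We use two results about them.

\begin{thm}[{\cite[Theorem 2.6.1, Proposition 5.0.1]{AP}, \cite[Theorem 3.3.6]{Pol}}]\label{APthm}
Let $\tau$ be rational and let $N$ be an ample line bundle on $C$. Then
\[
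\{E\in D(X)\mid p_*(E\otimes N^n)\in\cQ(0,1]\text{ for all }n\gg0\}
\]
is a noetherian heart of a bounded t-structure. It is independent of $N$ and is preserved by tensoring with line bundles on $C$.
\end{thm}

\begin{thm}[{\cite{Liu}; see also \cite[\S4]{LMPSZ}}]\label{Liuthm}
Let $\tau$ be rational. A tilt of the heart in Theorem \ref{APthm} is the heart of a pre-stability condition with central charge $Z_\tau\circ d-iZ_\tau\circ r$. The tilted heart contains $\iota_{c*}\cQ(0,1]$ for every $c$.
\end{thm}

Liu tilts with respect to a slope function that is $+\infty$ on objects supported on fibers, which gives the last assertion. Local finiteness holds because the central charge has discrete image. We use no support property from \cite{Liu}.

The next proof contains the argument of the Positivity Lemma of Bayer--Macr\`i \cite{BM}.

\begin{lemma}\label{apriori}
Let $\sigma$ be a pre-stability condition with rational fiber $\tau$. Suppose that $\im w(F)\leq-\delta<0$ and $|w(F)|\leq b$ for all nonzero $\tau$-semistable $F$. Then $\sigma$ is a stability condition, with a support constant depending only on $g$, $b$, $\delta$ and $K_\tau$.
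\end{lemma}

\begin{proof}
Let $\psi\in\Phi$. Multiplication by a nonzero element of $\boldq[i]$ moves the phase $\psi$ to $1$. So Theorem \ref{APthm} applies to $\cQ(\psi-1,\psi]$ and provides a relative heart $\cA_\psi$.

Let $A\in\cA_\psi$ have $A_c\in\cQ(\psi)$. For $n\gg0$, the class $d(A)+n\,r(A)$ is that of an object of $\cQ(\psi-1,\psi]$. Since $e^{-i\pi\psi}Z_\tau(r(A))$ is real, we obtain
\[
\im\bigl(e^{-i\pi\psi}Z_\tau(d(A))\bigr)\leq0 .
\]
By assumption, $\im(e^{-i\pi\psi}W(r(A)))\leq-\delta|Z_\tau(A_c)|$. The sum of these two inequalities is \eqref{margin}, so Proposition \ref{support} applies.
\end{proof}

\subsection{Proof of Theorem \ref{productthm}}

By Corollary \ref{embedding}, we need only identify the image.

Let $\sigma\in\Stab(X)$, let $F\in\cQ(\psi)$ be nonzero, and let $N$ be a line bundle of degree $g-1$. Every fiber of $N\boxtimes F$ is $F$, and $Z(N\boxtimes F)=W(F)$. So \eqref{necessary} gives $\im w(F)\leq-\epsilon$, and the image lies in $\mathcal U(Y)$.

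Conversely, let $(\tau,W)\in\mathcal U(Y)$, and suppose first that $\tau$ is rational. Let $\sigma_0$ be the pre-stability condition of Theorem \ref{Liuthm}. The heart of each slicing $\cQ_c$ of Proposition \ref{restrict} contains $\cQ(0,1]$, hence equals it. The central charges also agree, so $\sigma_0$ has fiber $\tau$. By Lemma \ref{apriori}, $\sigma_0$ is a stability condition.

Consider the segment from $-iZ_\tau$ to $W$. The hypotheses of Lemma \ref{apriori} hold along it with fixed $b$ and $\delta$; the bound $b$ exists because $\tau$ has a support constant. So there is a single support constant $K$ for all stability conditions with fiber $\tau$ over this segment. By (D), we can lift the segment in finitely many steps of length less than $1/K$, starting at $\sigma_0$. The fiber remains $\tau$, and so $(\tau,W)$ is in the image.

Now let $\tau$ be arbitrary, and choose rational $\tau_n\to\tau$. If $F$ is $\tau_n$-semistable, the phases of its HN factors $F_j$ for $\tau$ lie in an interval whose length tends to zero uniformly in $F$. Hence, uniformly in $F$,
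\[
\sum_j|Z_\tau(F_j)|=(1+o(1))\,|Z_\tau(F)|,\qquad\|v(F)\|\leq(K_\tau+o(1))\,|Z_\tau(F)| .
\]
In particular $Z_{\tau_n}(F)/Z_\tau(F)\to1$ uniformly, and $W(F)/Z_{\tau_n}(F)$ differs by $o(1)$ from a convex combination of the numbers $W(F_j)/Z_\tau(F_j)$. So for large $n$ the pairs $(\tau_n,W)$ lie in $\mathcal U(Y)$, with constants $b$, $\delta$ and $K_{\tau_n}$ that can be chosen independently of $n$.

By the rational case and Lemma \ref{apriori}, these pairs come from stability conditions $\sigma_n$ with a common support constant. For large $n$, fact (D) therefore lifts the segment from $(Z_{\tau_n},W)$ to $(Z_\tau,W)$ to a path starting at $\sigma_n$. The fibers along this path form a lift, starting at $\tau_n$, of the segment from $Z_{\tau_n}$ to $Z_\tau$. For large $n$ that lift ends at $\tau$. This completes the proof of Theorem \ref{productthm}.\qed

\section{Stability Conditions on Ruled Surfaces}\label{ruled}

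In this section $X=S={\mathbf P}(\cV)$ is of type R. We write $E(k)=E\otimes\theo_S(k)$ for $k\in{\mathbf Z}$, and we put
\[
\kappa=\mu_{\max}(\cV)-\mu(\cV)\geq0 .
\]

We begin by recalling the description of $\Stab(\pline)\cong\boldc^2$ from \cite{Oka} and \cite{Mac}. It is covered by open sets $\Theta_k$, $k\in{\mathbf Z}$, on which $\theo(k)$ and $\theo(k+1)$ are stable. Their masses and their phases $\phi_0,\phi_1$ are coordinates on $\Theta_k$, subject only to $\phi_0<\phi_1$. If $\phi_1-\phi_0\geq1$, these two bundles are the only stable objects up to shift, and we call $\tau$ \emph{algebraic}. Otherwise we call $\tau$ \emph{geometric}. It is then a translate of slope stability by $\widetilde{GL}{}_2^+(\boldr)$, and its stable objects are the shifts of the line bundles and of the skyscraper sheaves $\theo_x$.

\subsection{The Classification}

\begin{thm}\label{ruledthm}
Let $S={\mathbf P}(\cV)$ be a geometrically ruled surface over a curve of positive genus. The map $\sigma\mapsto(\tau,W)$ identifies $\Stab(S)$ with the set of pairs in $T\Stab(\pline)$ for which
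\begin{enumerate}
\item $\displaystyle\im\frac{W(\theo(k))}{Z_\tau(\theo(k))}<0$ whenever $\theo(k)$ is $\tau$-stable; and
\item $\displaystyle\im\frac{W(\theo_x)-\kappa Z_\tau(\theo)}{Z_\tau(\theo_x)}<0$ if $\tau$ is geometric.
\end{enumerate}
\end{thm}

\begin{cor}
The manifold $\Stab(S)$ depends only on $\kappa$. For $S={\mathbf P}(L\oplus\theo)$ one has $\kappa=|\deg L|/2$; in particular, $\Stab(S)\cong\Stab(C\times\pline)$ whenever $\deg L=0$.
\end{cor}

\begin{remark}
The fibers of $\Stab(S)\to\Stab(\pline)$ are convex, and they contain $-iyZ_\tau$ for $y\gg0$. A partition of unity therefore gives a section onto which $\Stab(S)$ deformation retracts. This recovers the contractibility of $\Stab(S)$ proved in \cite[Theorem D]{CS}.
\end{remark}

We first check that the inequalities are necessary. For a sheaf $A$ on $C$,
\begin{equation}\label{pullback}
Z(q^*A(k))=\operatorname{rk}A\cdot W(\theo(k))+\bigl(\deg A+k\mu(\cV)\operatorname{rk}A\bigr)Z_\tau(\theo(k)).
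\end{equation}
Applying \eqref{necessary} to $\theo_S(k)$ shows that the expression in (1) is at most $-\epsilon$. If $\tau$ is geometric and $\kappa=0$, then (2) follows on letting $k\to\infty$. If $\kappa>0$, the destabilizing line subbundle of $\cV$ defines a section $\Gamma\subset S$ of class $\xi-\kappa f$, and (2) is \eqref{necessary} for $\theo_\Gamma$.

\subsection{Existence: The Algebraic Case}

Let $\tau\in\Theta_k$. For $j=0,1$ put $w_j=W(\theo(k+j))/Z_\tau(\theo(k+j))$, and assume that $\im w_j<0$. For $t\in\boldr\cup\{+\infty\}$, define
\[
\varphi_0(t)=\phi_0+\tfrac1\pi\arg(t+w_0),\qquad\varphi_1(t)=\phi_1+\tfrac1\pi\arg(t-\kappa+w_1).
\]
The arguments are taken in $(-\pi,0]$ and vanish at $t=+\infty$. Both functions are increasing. The construction in the next proof is a simple case of gluing (\cite{CP}, \cite{Uch}).

\begin{lemma}\label{glue}
If $\inf_t(\varphi_1(t)-\varphi_0(t))>0$, then $(\tau,W)$ comes from a stability condition on $S$.
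\end{lemma}

\begin{proof}
Let $\cD_j=q^*D(C)\otimes\theo_S(k+j)$. By Orlov's theorem, $D(S)=\langle\cD_0,\cD_1\rangle$ is a semiorthogonal decomposition. Correspondingly, write $Z=Z_0+Z_1$, where $Z_j$ agrees with $Z$ on $\cD_j$ and vanishes on the other factor. By \eqref{pullback}, $Z_j$ is injective on the real plane spanned by the classes of $\cD_j$. Choose $s_0\in(0,1)$ with $\varphi_1+s_0>\varphi_0+1$ everywhere, and put
\[
Z^s=Z_0+e^{i\pi s}Z_1,\qquad0\leq s\leq s_0 .
\]
Let $\tau^s\in\Theta_k$ be obtained from $\tau$ by replacing $\phi_1$ with $\phi_1+s$.

We first construct a stability condition with charge $Z^{s_0}$. Let $A$ and $B$ be semistable sheaves on $C$, where torsion sheaves have slope $+\infty$. Give $q^*A(k)$ and $q^*B(k+1)$ the respective phases
\[
\varphi_0\bigl(\mu(A)+k\mu(\cV)\bigr)\qquad\text{and}\qquad s_0+\varphi_1\bigl(\mu(B)+\mu_{\max}(\cV)+k\mu(\cV)\bigr).
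\]
By \eqref{pullback}, this defines slicings $\cP_j$ of $\cD_j$ that are compatible with $Z^{s_0}$. We have
\[
\Hom\bigl(q^*A(k),q^*B(k+1)[n]\bigr)=\Ext^n_C(A,B\otimes\cV).
\]
A nonzero map with $n=0$ forces $\mu(A)\leq\mu(B)+\mu_{\max}(\cV)$, so it raises the phase by more than $1$. For $n=1$, the source has phase at most $\phi_0$, and the target has phase greater than $\phi_1+s_0>\phi_0+1$. Thus
\begin{equation}\label{gap}
\Hom(\cP_0(a),\cP_1(a'))=0\qquad\text{for }a'\leq a+1 .
\end{equation}

Put $\cP(a)=\cP_0(a)\oplus\cP_1(a)$. Every $E$ sits in a triangle $E_1\to E\to E_0$ with $E_j\in\cD_j$; concatenate the HN filtrations of $E_1$ and $E_0$. Whenever a factor from $\cD_1$ is followed by a factor from $\cD_0$ of greater or equal phase, their extension splits by \eqref{gap}. We may then interchange or combine them, and after finitely many steps we have an HN filtration. So $\cP$ is a slicing. The injectivity of the $Z_j$ gives a support constant. The resulting stability condition has fiber $\tau^{s_0}$, since the $\tau^{s_0}$-semistable objects are sums of shifts of $\theo(k)$ and $\theo(k+1)$.

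Now consider the quadratic form
\[
Q=\re\bigl(e^{i\pi s_0/2}Z_1\overline{Z_0}\bigr).
\]
On an object of $\cP(a)$ it equals $|Z_0||Z_1|\cos(\pi s_0/2)\geq0$. On the kernel of $Z^s$ it equals $-|Z_0|^2\cos\pi(s-s_0/2)$, and so it is negative definite there for $0\leq s\leq s_0$. By (D), the path $Z^s$ lifts all the way to $s=0$. By continuity, the fibers along the lift are the $\tau^s$. This proves the lemma.
\end{proof}

The difference $\varphi_1-\varphi_0$ is everywhere greater than $\phi_1-\phi_0-1$, and it tends to $\phi_1-\phi_0$ as $t\to\pm\infty$. If $\tau$ is algebraic, its infimum is therefore positive. So Lemma \ref{glue} proves Theorem \ref{ruledthm} over every algebraic $\tau$.

\subsection{Existence: The Geometric Case}

Fix a geometric $\tau$.

\begin{lemma}\label{geometric}
Suppose that $W$ satisfies conditions (1) and (2) of Theorem \ref{ruledthm}. Then relative hearts exist at all $\psi\in\Phi$, and \eqref{margin} holds for some $\delta>0$.
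\end{lemma}

\begin{proof}
We have $\im(Z_\tau(\theo)/Z_\tau(\theo_x))<0$, so condition (2) implies $\im(W(\theo_x)/Z_\tau(\theo_x))<0$. This number is the limit of the expressions in (1) as $k\to\pm\infty$. Hence there is a $\delta>0$ such that all the expressions in (1) and (2) are at most $-\delta$. Up to shift, there are two kinds of phases $\psi$ to consider.

Suppose first that $\psi$ is the phase of $\theo_x$. Then $\cQ(\psi-1,\psi]=\Coh(\pline)$, and we take $\cA_\psi=\Coh(S)$. An object $A$ as in \eqref{margin} is a torsion sheaf, so $c_1(A)=n\xi+ef$ is effective or zero. Since $\mu_{\max}(\operatorname{Sym}^n\cV)\leq n\mu_{\max}(\cV)$, we have $e\geq-n\kappa$. Moreover $r(A)=n[\theo_x]$, and $d(A)$ is $e[\theo]$ plus a rational multiple of $[\theo_x]$. Therefore
\[
\im\frac{Z(A)}{Z_\tau(\theo_x)}=\im\frac{nW(\theo_x)+eZ_\tau(\theo)}{Z_\tau(\theo_x)}\leq n\,\im\frac{W(\theo_x)-\kappa Z_\tau(\theo)}{Z_\tau(\theo_x)}\leq-n\delta,
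\]
which is \eqref{margin}.

Suppose next that $\psi$ is the phase of $\theo(k)$. Then $\cQ(\psi-1,\psi]$ is generated by the $\theo(j)$ with $j\leq k$, the $\theo(j)[-1]$ with $j>k$, and the $\theo_x[-1]$. Take
\[
\cA_\psi=\bigl\{A\ \big|\ q_*(A(-k-1))\text{ and }q_*(A(-k-2))\text{ lie in }\Coh(C)[-1]\bigr\}.
\]
The relative tilting bundle $\theo_S(k+1)\oplus\theo_S(k+2)$ identifies this category, up to shift, with the coherent modules over a finite $\theo_C$-algebra. So it is a relative heart.

If $A\in\cA_\psi$ and $A_c\cong\theo(k)^{\oplus n}$, then $q_*(A(-k-1))=T[-1]$ for a torsion sheaf $T$. Orlov's decomposition gives a triangle
\[
q^*T(k+1)[-1]\longrightarrow A\longrightarrow q^*B(k)
\]
in which $B\in D(C)$ has rank $n$. By \eqref{pullback},
\[
\im\frac{Z(A)}{Z_\tau(\theo(k))}=n\,\im\frac{W(\theo(k))}{Z_\tau(\theo(k))}-\operatorname{length}(T)\,\im\frac{Z_\tau(\theo(k+1))}{Z_\tau(\theo(k))}\leq-n\delta .
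\]
This is again \eqref{margin}.
\end{proof}

For $W_0=-iyZ_\tau$ with $y\gg0$, the difference $\varphi_1-\varphi_0$ is uniformly close to $\phi_1-\phi_0>0$. By Lemma \ref{glue}, the pair $(\tau,W_0)$ comes from a stability condition; in particular, it satisfies (1) and (2).

Let $W$ be any solution of (1) and (2). Condition \eqref{margin} is convex in $W$, so by Lemma \ref{geometric} it holds with a single $\delta$ along the segment from $W_0$ to $W$. Suppose that $W'$ lies on this segment and that $(\tau,W')$ comes from a stability condition, with central charge $Z$. For its semistable objects $E$, the Mass Lemma gives
\[
\|r(E)\|\leq K_\tau|Z(E)|/\delta,
\]
and \eqref{charge} gives
\[
|Z_\tau(d(E))|\leq|Z(E)|+\|W'\|\,\|r(E)\| .
\]
Since $\tau$ is geometric, $Z_\tau$ is injective on $\Lambda_\boldr$. These two estimates therefore give a support constant that is independent of $W'$. By (D), the segment lifts in finitely many steps, and so $(\tau,W)$ comes from a stability condition. This completes the proof of Theorem \ref{ruledthm}.\qed

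\end{document}
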